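\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\SH}{SH}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}

\title{\textbf{LOCAL UNIFORMIZATION OVER IMPERFECT FIELDS IN LARGE CHARACTERISTIC}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
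\maketitle

\begin{abstract}
We prove local uniformization for quasi-excellent local domains of dimension $n$ and characteristic $p>(4n)^{n^2}$ with infinite residue field. The bound does not depend on the residue field, so the theorem applies to varieties over every imperfect field of such a characteristic. We deduce finiteness and duality theorems for motivic direct images in which $p$ is not inverted.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many finiteness theorems for open varieties are proved by passing to a regular compactification. Achet \cite{achet} obtained in this way the representability of the restricted Picard functor for those forms of affine space that have one. In characteristic $p$, regular compactifications are known to exist up to dimension three, by work of Cossart and Piltant \cite{cp}. Beyond that one usually turns to de Jong's alterations \cite{dejong}, at the cost of losing track of $p$-torsion. Rosengarten \cite{ros} recovered the $p$-torsion for line bundles on all regular varieties, by a descent argument particular to line bundles. For other invariants one would like to remove the singularities themselves. One needs to do so over imperfect fields, where the unipotent parts of these Picard functors occur.

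The local form of this problem is Zariski's problem of local uniformization, which he solved in characteristic zero \cite{zariski}. In characteristic $p$ it has been solved for Abhyankar valuations with separable residue field \cite{kk1}, and after various extensions of the function field \cite{kk2,temkin,ilo}. Imperfect fields cause additional difficulties, even for weak consequences of local uniformization; see \cite{adf,kk3}. (We make no use of proposed approaches to resolution in general, such as \cite{tian}.)

Our main result solves the problem, with no extension of the fraction field, once the characteristic is large in terms of the dimension. Put
\[
C(n):=(4n)^{n^2}.
\]

\begin{theorem}\label{main}
Let $n\geq 1$, and let $R$ be a quasi-excellent local domain of dimension at most $n$ and characteristic $p>C(n)$, with infinite residue field. For every valuation ring $V$ of $\Frac(R)$ dominating $R$, there is a finitely generated $R$-subalgebra of $V$ that is regular at the center of $V$.
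\end{theorem}

The residue field may have any degree of imperfection, finite or not. The theorem therefore covers varieties of \emph{arbitrary} dimension over an infinite field, at all valuations whose center has codimension at most $n$. For varieties of dimension $n$ it gives the following substitute for a regular compactification.

\begin{corollary}\label{resolving}
Let $K$ be an infinite field of characteristic $p>C(n)$, and $X$ an integral projective $K$-scheme of dimension at most $n$. There are finitely many projective birational morphisms $X_i\to X$ such that each valuation of $K(X)/K$ is centered at a regular point of some $X_i$.
\end{corollary}

\begin{proof}
Taking a projective closure in Theorem \ref{main} gives such a model for any one valuation. The valuations centered in its regular locus form an open subset of the Riemann--Zariski space of $K(X)/K$, and this space is quasi-compact.
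\end{proof}

These results are local, and we do not construct a single regular compactification. We also leave open the cases of small characteristic, mixed characteristic, and finite residue field. The local statement nevertheless suffices for a general finiteness theorem.

For a separated $K$-scheme $a\colon S\to\Spec(K)$ of finite type, let $\SH(S)$ be the stable motivic homotopy category, and set $\omega_S:=a^!\one$ and $D_S:=\iHom(-,\omega_S)$. Let $\calC_n(S)$ be the thick subcategory generated by the Tate twists of $f_!\one_X$, where $f\colon X\to S$ is separated of finite type and $\dim X\leq n$. Its objects are constructible.

\begin{theorem}\label{motivic}
Let $K$ be an infinite field of characteristic $p>C(n)$, and let $g\colon S\to T$ be a morphism of separated $K$-schemes of finite type.
\begin{itemize}
\item[(i)] $D_S$ preserves $\calC_n(S)$, and $M\to D_SD_SM$ is an isomorphism for all $M\in\calC_n(S)$.
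\item[(ii)] $g_*$ carries $\calC_n(S)$ into $\calC_n(T)$. In particular, $g_*\one_S$ is constructible if $\dim S\leq n$.
\item[(iii)] If $K$ is perfect, then $\Sigma^\infty X_+$ is dualizable in $\SH(K)$ for every smooth $K$-variety $X$ of dimension at most $n$.
\end{itemize}
\end{theorem}

Statements of this kind were known under resolution of singularities \cite{ayoub}, or after inverting $p$ \cite{bd,ek}. Like the restricted Picard functor, a direct image in $\SH(K)$ records the cohomology of $X\times T$ for all smooth test schemes $T$. Part (ii) is thus a counterpart of Rosengarten's theorem that is not confined to weight one.

The main step in the proof of Theorem \ref{main} is the following result, which holds in every characteristic.

\begin{theorem}\label{parameters}
Let $K$ be an infinite field and $L/K$ a finitely generated extension of transcendence degree $n\geq 2$. Let $v$ be a valuation of $L/K$ whose residue field is algebraic over $K$ and whose value group $\Gamma$ has rational rank $r$. Let $\Lambda_0\subset\Gamma$ be a finitely generated subgroup. Then there is a local ring $A$, essentially of finite type over $K$, with fraction field $L$ and dominated by $v$, that has a system of parameters $t_1,\dots,t_r,y_1,\dots,y_{n-r}$ such that:
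\begin{itemize}
\item[(i)] the $v(t_i)$ are linearly independent and generate a group containing $\Lambda_0$;
\item[(ii)] the ideal $(t,y)$ has multiplicity at most $C(n)$.
\end{itemize}
\end{theorem}

Here is an outline of the argument. We start from Albanese's observation \cite{albanese} that a high Veronese embedding of an $n$-fold in $\mathbf{P}^{N-1}$ has degree about $n!N$. Albanese, and Abhyankar in his work on threefolds \cite{abhbook}, exploit this by projecting repeatedly from rational points of high multiplicity. In our situation the center of $v$ may be an inseparable point of enormous degree, and we must also control the value group. So we degenerate the variety, in a single step, by means of a basis of linear forms adapted to $v$. (Degenerations attached to valuations are central to Teissier's approach to uniformization \cite{teissier}; see also \cite{km}.) The valuation singles out a torus orbit in the limit, and this orbit spans all of $\mathbf{P}^{N-1}$. We show that a scheme of degree comparable to $N$ has bounded multiplicity along any such subvariety. The proof involves only Hilbert functions, so inseparability plays no role in it. This gives Theorem \ref{parameters}.

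When $p>C(n)$ and $\Lambda_0$ is large enough, the completion of $A$ is unramified at $v$ over $\kappa[[t,y]]$. Here $\kappa$ is a coefficient field, which in general does not contain $K$. We are thereby reduced to a polynomial ring in which the variables $t_i$ account for the whole rational rank. In the main case, we replace $v$ by the Gauss valuation of a small disc in the last variable. This valuation has a center of smaller codimension, so it can be uniformized by induction. A general translate of the resulting model then uniformizes $v$.

The paper is organized as follows. In \S\ref{multsec} we prove the bound on multiplicities, and in \S\ref{paramsec} we deduce Theorem \ref{parameters}. In \S\ref{descentsec} we introduce a form of uniformization that can be moved through completions and unramified covers. We prove Theorem \ref{main} in \S\ref{lusec} and Theorem \ref{motivic} in \S\ref{motsec}.

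\subsection{Notation And Conventions}

Valuations are written additively. A semivaluation may take the value $\infty$ on a nonzero prime ideal, called its support. If $v\geq0$ on a ring $A$, then $A_v$ is the localization of $A$ at the prime ideal $\{v>0\}$. For a noetherian local ring $A$ of dimension at most $d$ and an ideal of definition $J$, we put
\[
e_d(J;A):=\lim_{j\to\infty} d!\,\mathrm{length}(A/J^j)/j^d,
\]
and we write $e_d(A)$ when $J$ is the maximal ideal. We use the standard properties of multiplicities and reductions from \cite[Chs.\,8, 11]{hs}. The Hilbert function of an embedded projective scheme $Y$ is denoted $H_Y$.

\section{Multiplicities along spanning subvarieties}\label{multsec}

In this section we bound the multiplicity of a projective scheme along a subvariety that lies in no hyperplane. We begin with a lower bound for the growth of Hilbert functions. Note that $Y$ below need not be geometrically reduced.

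\begin{lemma}\label{growth}
Let $K$ be a field and $Y\subset\mathbf{P}^m_K$ an integral closed subscheme of dimension at least $j\geq1$. For all integers $1\leq a\leq d$,
\[
H_Y(d)\geq \frac{1}{j!}\Bigl(\frac{d}{4a}\Bigr)^jH_Y(a).
\]
\end{lemma}

\begin{proof}
Dividing by the $a$th power of a nonzero linear form, we identify the forms of degree $a$ on $Y$ with a subspace $U\subset K(Y)$ that contains $1$ and generates $K(Y)$. It contains $j$ algebraically independent elements. Choose a valuation $\nu$ of $K(Y)/K$ for which these have linearly independent values. The finite set $E:=\nu(U\setminus0)$ then spans a $\mathbf{Q}$-vector space of dimension $j'\geq j$. Choose $g_1,\dots,g_{j'}\in U$ whose values form a basis of this space with determinant as large as possible in absolute value. By Cramer's rule, every element of $E$ has coordinates in $[-1,1]$ in this basis.

It follows that the sets $E+3\sum_{i\leq j}\alpha_i\nu(g_i)$, for $\alpha\in\mathbf{N}^j$, are pairwise disjoint. Hence the sum of the subspaces $Ug^{3\alpha}$ is direct. Put $u:=\lfloor d/a\rfloor$ and $b:=\lfloor (u-1)/3\rfloor$. The subspaces with $|\alpha|\leq b$ lie in $U^u$, so
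\[
H_Y(d)\geq\dim U^u\geq\binom{b+j}{j}H_Y(a)\geq\frac{(b+1)^j}{j!}H_Y(a).
\]
Finally, $d/a<u+1\leq 4(b+1)$.
\end{proof}

In the next proof we cut out a subvariety by hypersurfaces of successively least degree, a device familiar from interpolation estimates such as those of \cite{chph}.

\begin{proposition}\label{spanning}
Let $K$ be an infinite field and $G$ a graded $K$-algebra with $G_0=K$, generated by an $N$-dimensional space $G_1$. Suppose that $X:=\Proj(G)$ has dimension $n$ and degree $\Delta$. Let $\p\subset G$ be a homogeneous prime with $\p_1=0$, defining a subvariety $Z$ of dimension $r\geq1$. Then
\[
e_{n-r}(\calO_{X,Z})\leq 4^n\,\frac{\Delta}{N}\prod_{j=r+1}^n4^jj!.
\]
\end{proposition}

\begin{proof}
For $d\geq1$, let $b(d)$ be the largest dimension of an integral closed subscheme $Y$ of $X$ that contains $Z$ and on which $\p_d$ vanishes. The function $b$ is nonincreasing and equals $r$ for large $d$. We may assume that $b(1)=n$, since otherwise the multiplicity in question is zero. For $r<j\leq n$, let $a_j$ be the largest $d$ with $b(d)\geq j$, and put $a_{n+1}:=1$. Then $a_{n+1}\leq a_n\leq\dots\leq a_{r+1}$.

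We first bound $\deg Z$ from below. For $r<j\leq n$, choose an integral $Y\supset Z$ of dimension at least $j$ on which $\p_{a_j}$ vanishes. Then $H_Y(a_j)=H_Z(a_j)$ and $H_Y(a_{j+1})\geq H_Z(a_{j+1})$, so Lemma \ref{growth} gives
\[
H_Z(a_j)\geq\frac{1}{4^jj!}\Bigl(\frac{a_j}{a_{j+1}}\Bigr)^jH_Z(a_{j+1}).
\]
Multiplying these inequalities and using $H_Z(1)=N$, we obtain
\[
H_Z(a_{r+1})\geq N\,a_{r+1}^{\,r}\prod_{j=r+1}^n\frac{a_j}{4^jj!}.
\]
Lemma \ref{growth} for $Z$, with $d\to\infty$, shows that $\deg Z\geq H_Z(a_{r+1})/(4a_{r+1})^r$. Therefore
\begin{equation}\label{lower}
\deg Z\geq 4^{-r}N\prod_{j=r+1}^n\frac{a_j}{4^jj!}.
\end{equation}

Next, for $j=n,n-1,\dots,r+1$ in turn, choose $g_j\in\p_{a_j+1}$ vanishing on none of the $j$-dimensional components of $V(g_n,\dots,g_{j+1})$ that contain $Z$. This is possible because $b(a_j+1)<j$ and $K$ is infinite. Inductively, the components of $V(g_n,\dots,g_j)$ containing $Z$ have dimension less than $j$. So the $g_j$ generate an ideal of definition $J$ of $\calO_{X,Z}$.

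Start with the $n$-cycle of $X$, intersect successively with $g_n,\dots,g_{r+1}$, and before and after each step discard the components not containing $Z$. By the associativity formula for multiplicities, the resulting cycle is $e_{n-r}(J;\calO_{X,Z})[Z]$. B\'ezout's theorem gives
\[
e_{n-r}(\calO_{X,Z})\deg Z\leq e_{n-r}(J;\calO_{X,Z})\deg Z\leq\Delta\prod_{j=r+1}^n(a_j+1).
\]
Since $a_j+1\leq2a_j$, the proposition follows from (\ref{lower}).
\end{proof}

\section{Parameters of bounded multiplicity}\label{paramsec}

In this section we prove Theorem \ref{parameters} by applying Proposition \ref{spanning} to a degeneration defined by the valuation. We will use the following standard form of Perron's algorithm; see \cite{elliott}.

\begin{lemma}\label{perron}
Given finitely many nonnegative elements of a finitely generated totally ordered abelian group, there is a basis of the group, consisting of positive elements, in which each of them has nonnegative coordinates.
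\end{lemma}

\begin{proof}[Proof of Theorem \ref{parameters}]
The valuation is nontrivial, so $r\geq1$. We may assume that $\Lambda_0$ has rank $r$. Choose a finite-dimensional $K$-subspace $W_0\subset L$ that contains $1$, generates $L$, and whose values generate a group containing $\Lambda_0$. There is $\delta>0$ such that $\dim W_0^j\sim\delta j^n/n!$. Let $W:=W_0^m$ and $N:=\dim W$. The graded ring $\bigoplus_jW^j$ has degree $\Delta=\delta m^n$, and we fix $m$ so large that
\begin{equation}\label{albanese}
\Delta\leq2\,n!\,N.
\end{equation}

Since $v$ is trivial on $K$, it defines a finite flag in $W$. Choose a basis $w_1=1,w_2,\dots,w_N$ adapted to this flag, so that $v(\sum c_iw_i)=\min\{v(w_i):c_i\neq0\}$. Let $\Lambda\supset\Lambda_0$ be the group generated by the $v(w_i)$. It is free of rank $r$.

For $\gamma\in\Lambda$, let $W^j_{\geq\gamma}$ and $W^j_{>\gamma}$ be the spans of those monomials of degree $j$ in the $w_i$ whose value is at least $\gamma$, respectively greater than $\gamma$. Consider the bigraded algebra
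\[
G:=\bigoplus_{j\geq0}\ \bigoplus_{\gamma\in\Lambda}W^j_{\geq\gamma}/W^j_{>\gamma}.
\]
It is generated by the classes $\bar w_i\in G_1$, and $\dim G_j=\dim W^j$. Thus $X:=\Proj(G)$ has dimension $n$ and degree $\Delta$. Let $\mathrm{gr}_vL$ be the associated graded ring of $v$, which is a domain. There is a bigraded homomorphism $G\to(\mathrm{gr}_vL)[T]$ sending $\bar w_i$ to $T$ times the initial form of $w_i$. Its kernel is a bihomogeneous prime $\p$, and $\p_1=0$ by the choice of basis. Let $Z:=V(\p)$.

Let $\bar A$ be the part of bidegree $(0,0)$ of $G[\bar w_1^{-1},\dots,\bar w_N^{-1}]$. The prime $\p$ induces the kernel $x$ of a $K$-algebra map from $\bar A$ to the residue field of $v$. That field is algebraic over $K$, so $x$ is maximal. The localized ring has a unit in every bidegree, so it is a Laurent polynomial ring over $\bar A$ in $r+1$ variables. Hence the open subscheme of $X$ on which no $\bar w_i$ vanishes is $\Spec(\bar A)\times\mathbf{G}_m^r$, and $Z$ meets it in $\{x\}\times\mathbf{G}_m^r$. In particular, $\dim Z=r$ and $\dim\bar A_x\leq n-r$. Proposition \ref{spanning} and (\ref{albanese}) now give
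\begin{equation}\label{bound}
e_{n-r}(\bar A_x)=e_{n-r}(\calO_{X,Z})\leq2\,n!\,4^n\prod_{j=2}^n4^jj!\leq(4n)^{\,n+n(n+1)/2-1}\leq C(n).
\end{equation}

It remains to lift $\bar A_x$ to a local ring of $L$. Let $M$ be the group of formal Laurent monomials in $w_2,\dots,w_N$ of value zero. Then $\bar A$ is a quotient of the noetherian ring $K[M]$. Choose finitely many generators of the kernel. By the definition of $G$, the image in $L$ of each generator is a $K$-linear combination of Laurent monomials of positive value. Apply Lemma \ref{perron} to the finitely many values that occur, and choose Laurent monomials $t_1,\dots,t_r$ whose values form the resulting basis of $\Lambda$. Each of the monomials that occur is then the product of an element of $M$ and a nonconstant monomial in the $t_i$ with nonnegative exponents.

Let $A$ be the localization at the center of $v$ of the $K$-subalgebra of $L$ generated by the image of $M$ and the $t_i$. It has fraction field $L$ and residue field finite over $K$, so $\dim A=n$. By construction there is a surjection $\bar A_x\to A/(t)$. Since $K$ is infinite, the maximal ideal of $\bar A_x$ has a reduction generated by $n-r$ elements. Let $y_1,\dots,y_{n-r}\in A$ lift their images. Then $(t,y)$ is a system of parameters of $A$, and $e_{n-r}((y);A/(t))\leq C(n)$ by (\ref{bound}).

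Let $\kappa$ be a coefficient field of $\widehat A$. The multiplicity of $(t,y)$ is the rank of $\widehat A$ over $\kappa[[t,y]]$. By Nakayama's lemma at the prime $(t)$, this is at most the rank of $\widehat A/(t)$ over $\kappa[[y]]$, which is $e_{n-r}((y);A/(t))$.
\end{proof}

\section{Descent through completions and unramified covers}\label{descentsec}

In this section we set up the form of uniformization used in the induction. It allows only modifications that are trivial away from the closed point, as these are insensitive to completion. Since completing may create elements of infinite value, we work with semivaluations. Similar reductions appear in \cite{cp} and \cite{ns}. We fix a prime $p$.

A \emph{pair} $(R,v)$ consists of a quasi-excellent local $\mathbf{F}_p$-algebra $(R,\m)$ with infinite residue field and a semivaluation $v\colon R\to[0,\infty]$ that is positive on $\m$, such that the support $H$ is different from $\m$ and $R_H$ is regular. Its dimension is that of $R$. We put
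\[
\calV:=\{x\in R_H: v(x)\geq0\}.
\]
A \emph{model} is a subring of $\calV$ of the form $R[x_1,\dots,x_s]_v$. Here and below, inside the domain $R_H$ we write $R$ for the image of $R$. Each model is again a pair, with the same ring $\calV$. Because $v$ is real-valued, for each $f\in R\setminus H$ we have $\m^M/f\subset\calV$ for all large $M$.

\begin{definition}\label{unifdef}
Fix $\pi\in\m\setminus H$. A model $R'$ is \emph{admissible} if $R'[1/\pi]$ is a localization of $R$. The pair is \emph{uniformizable} if every finite subset of $\calV$ lies in a regular admissible model.
\end{definition}

Uniformizability does not depend on $\pi$. Indeed, if $\pi'$ is another choice, then $R'[1/\pi]=R'[1/\pi']$ as soon as $R'$ contains $\pi^M/\pi'$ and $\pi'^M/\pi$.

\begin{lemma}\label{change}
Let $R'$ be a model of a pair $(R,v)$. Then $(R,v)$ is uniformizable if and only if $(R',v)$ is.
\end{lemma}

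\begin{proof}
Write $R'=R[g_1/f,\dots,g_s/f]_v$ with $f,g_i\in R$ and $f\notin H$. Let $R''$ be a model containing $R'$ and some $\pi^M/f$. Then $R''[1/\pi]$ contains $R'[1/f]$, which is a localization both of $R$ and of $R'$. So $R''$ is admissible for $R$ if and only if it is admissible for $R'$.
\end{proof}

For an open ideal $I\subset R$, choose $f\in I$ of least value and put $R_I:=R[I/f]_v$. This is the smallest model in which $I$ becomes principal, and $R_{IJ}$ is the smallest model containing $R_I$ and $R_J$.

\begin{lemma}\label{openideals}
The models $R_I$ are admissible, and every finite subset of $\calV$ lies in one of them. A pair is uniformizable if and only if, for every open ideal $I$, there is an open ideal $J$ such that $R_{IJ}$ is regular.
\end{lemma}

\begin{proof}
The model $R_I$ is admissible because $I$ contains a power of $\pi$. An element $g/h\in\calV$ with $h\notin H$ lies in $R_I$ for $I=(g,h)+\m^M$ and $M$ large.

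For the last assertion it suffices to show that an admissible model $R'$ containing some $\m^M/\pi$ has the form $R_J$. By admissibility we may write $R'=R[g_1/f,\dots,g_s/f]_v$, where $f\in R$ divides some $\pi^a$ in $R'$. Then $J:=(f,g_1,\dots,g_s)+\m^{aM}$ works.
\end{proof}

The semivaluation of a pair extends uniquely, by continuity, to $\widehat R$. Since $R\to\widehat R$ is a regular homomorphism, $(\widehat R,v)$ is again a pair.

\begin{lemma}\label{completion}
A pair $(R,v)$ is uniformizable if and only if $(\widehat R,v)$ is.
\end{lemma}

\begin{proof}
The two rings have the same open ideals. For such an ideal $I$, let $T_I(R)$ be the local ring at the center of $v$ of the blowup of $\Spec(R)$ along $I$. Blowing up commutes with flat base change, so $T_I(R)$ and $T_I(\widehat R)$ have the same completion. One is therefore regular if and only if the other is.

The model $R_I$ is the image of $T_I(R)$ in $R_H$. Choose $h\in R\setminus H$ that kills the kernel of $R\to R_H$. It also kills the kernel of $T_I(R)\to R_H$. Put $I_0:=(h)+\m^M$, with $M$ so large that $h$ has least value in $I_0$. If $I$ is the product of $I_0$ and another open ideal, then $I_0T_I(R)$ is invertible and generated by $h$. So $h$ is a nonzerodivisor in $T_I(R)$, and $T_I(R)=R_I$. The same reasoning applies to $\widehat R$, and we conclude by Lemma \ref{openideals}.
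\end{proof}

\begin{lemma}\label{support}
Let $(R,v)$ be a pair with support $H$. If $(R/H,v)$ is uniformizable, then so is $(R,v)$.
\end{lemma}

\begin{proof}
Choose $x_1,\dots,x_h\in H$ forming a regular system of parameters of $R_H$, and $a\in R\setminus H$ with $aH\subset(x_1,\dots,x_h)$. Given a finite subset of $\calV$, choose an open ideal $I$ such that $R_I$ contains this subset and some $\pi^M/a$. By Lemma \ref{openideals} for $R/H$, there is an open ideal $J\subset R$ such that $R'/H'$ is regular, where $R':=R_{IJ}$ and $H'$ is the support of $v$ in $R'$.

The ring $R'[1/\pi]$ is a localization of $R$ in which $a$ is a unit. Hence $\pi^bH'\subset(x_1,\dots,x_h)R'$ for some $b$. Put $x_i':=x_i/\pi^b$, and consider the admissible model $R'':=R'[x_1',\dots,x_h']_v$. The ideal $(x_1',\dots,x_h')R''$ contains $H'$ and lies in the support, so the quotient by it is $R'/H'$. This ideal is therefore the support, a prime of height $h$. The maximal ideal of $R''$ is thus generated by $h+\dim(R'/H')\leq\dim R''$ elements, and $R''$ is regular.
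\end{proof}

The next lemma lets us return from complete rings to varieties.

\begin{lemma}\label{algebraize}
Let $(R,v)$ be a pair with $R$ complete and $H=0$. There is a pair $(A,v')$, with $A$ essentially of finite type over a field and $\dim A\leq\dim R$, that is uniformizable if and only if $(R,v)$ is.
\end{lemma}

\begin{proof}
By the Cohen--Gabber theorem \cite[Th.\,7.1]{go}, $R$ is finite and generically \'etale over a subring $S=\kappa[[x_1,\dots,x_m]]$. Choose $z\in R$ generating the extension of fraction fields. Let $g\in S[Z]$ be its minimal polynomial and $\delta\neq0$ the discriminant of $g$. Choose an open ideal $I\subset S$ and an integer $M$ such that $(x)^MS_I\subset\delta^2S_I$. Both $R$ and $R':=S_I[z]_v$ are models of $S[z]$, so by Lemma \ref{change} we may replace $R$ by $R'$.

Let $S'$ be the model of $\kappa[x]_{(x)}$ defined by the open ideal corresponding to $I$. The rings $S'$ and $S_I$ have the same completion $(T,\n)$. Choose a monic $g_1\in\kappa[x][Z]$ of the same degree as $g$ and congruent to it modulo $(x)^{M+1}$. Then $g_1\equiv g$ modulo $\delta^2\n$.

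In $E:=T[Z]/(g)$, the element $g'(Z)$ divides $\delta$. So $g_1'(Z)$ is a unit multiple of $g'(Z)$, and $g_1(Z)\in g_1'(Z)^2\n E$. By Hensel's lemma \cite[Th.\,7.3]{eisenbud}, $g_1$ has a root in $E$ congruent to $Z$ modulo $\n E$. The resulting map $T[Z]/(g_1)\to E$ of finite free $T$-algebras is an isomorphism modulo $\n$, hence an isomorphism.

The completion of $R'$ is a factor of $E$. It is therefore also the completion of a localization $A$ of $S'[Z]/(g_1)$. Let $v'$ be the restriction of $v$ to $A$. By faithful flatness, $A$ is regular at the support of $v'$. Now apply Lemma \ref{completion} to $A$ and to $R'$.
\end{proof}

\begin{lemma}\label{unramified}
Let $S\subset R$ be a finite extension of local domains, and suppose that $(R,v)$ and $(S,v)$ are pairs with zero support. Suppose that $[\Frac(R):\Frac(S)]<p$ and that the two fields have the same value group. If $(S,v)$ is uniformizable, then so is $(R,v)$.
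\end{lemma}

\begin{proof}
Let $V_S\subset V_R$ be the valuation rings. The extension of henselized fields has degree less than $p$. It therefore has no defect, by Ostrowski's lemma, and its residue field extension is separable. As the value groups agree, it is unramified. Hence $V_R$ is local-\'etale over $V_S$ \cite[Ch.\,X]{raynaud}. That is, $V_R=V_S[z]_v$, where $z$ is a root of a monic $g\in V_S[Z]$ with $v(g'(z))=0$. Write $z=a/s$ with $a\in R$ and $s\in S$, and take $\pi\in S$.

Let $S'$ be a regular admissible model of $S$ containing the coefficients of $g$ and some $\pi^M/s$. The localization of $S'[Z]/(g)$ at the center of $v$ is local-\'etale over $S'$, hence a regular local domain. Its map to $V_R$ is injective, because the kernel lies over the zero ideal of $S'$. Thus $R':=S'[z]_v$ is regular. For $S'$ large enough, $R'$ contains $R$ and any given finite subset of $V_R$. Finally, $R'[1/\pi]$ is a localization of the compositum $S'[1/\pi]\cdot R$, which contains $z$ and is a localization of $R$.
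\end{proof}

\section{Local uniformization}\label{lusec}

In this section we prove Theorem \ref{main} by induction on the dimension. We first treat the polynomial rings to which Theorem \ref{parameters} will lead.

\begin{proposition}\label{polynomial}
Assume that all pairs of dimension less than $n$ are uniformizable. Let $\kappa$ be an infinite field of characteristic $p$, and let $P:=\kappa[t_1,\dots,t_r,y_1,\dots,y_{n-r}]$. Let $v$ be a real valuation of $\Frac(P)/\kappa$, positive on the variables, with value group $\Gamma$ and with residue field algebraic over $\kappa$. If the $v(t_i)$ form a basis of $\Gamma\otimes\mathbf{Q}$, then $(P_v,v)$ is uniformizable.
\end{proposition}

\begin{proof}
Let $V$ be the valuation ring, let $\pi:=t_1$, and let $\Sigma\subset V\setminus0$ be finite.

Suppose first that $r=n$. Distinct monomials then have distinct values. So each element of $\Sigma$ is a Laurent monomial of nonnegative value times a ratio of two Laurent polynomials, each with nonzero constant term and with all other terms of positive value. Apply Lemma \ref{perron} to the monomials involved, to the $t_i$, and to $\pi^M/(t_1\cdots t_n)$ for large $M$. We get new monomial coordinates $t'$, and $\kappa[t']_v$ is a regular admissible model containing $\Sigma$.

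Now let $r<n$. Write $P=P_0[y]$, where $y$ is the last variable, and put $B:=\Frac(P_0)$. We may assume that $y\in\Sigma$. The group $v(B^\times)\subset\mathbf{R}$ is either dense or cyclic.

\medskip\noindent\emph{The dense case.}
Extend $v$ to $\overline B(y)$, where $\overline B$ is an algebraic closure of $B$. By our hypotheses, $\overline B(y)$ has the same value group and residue field as $\overline B$. Hence the set of values $v(y-\beta)$, for $\beta\in\overline B$, has no largest element.

Choose a finite set $\mathcal F\subset B[y]\setminus0$, containing $y$, such that each element of $\Sigma$ is a ratio of two members of $\mathcal F$. Let $\gamma>0$ be the largest value of $v(y-\alpha)$, as $\alpha$ runs through the roots of the members of $\mathcal F$. Choose $\beta\in\overline B$, and then $\tau\in B$, such that
\[
\gamma<v(\tau)<v(y-\beta).
\]
For $h\in\overline B[y]$, let $w(h)$ be the least value under $v$ of a coefficient of $h(y+\tau T)$, regarded as a polynomial in $T$. This defines a real valuation $w$ of $\overline B(y)$ that agrees with $v$ on $\overline B$, and
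\[
w(y-\alpha)=\min\{v(y-\alpha),v(\tau)\}\qquad(\alpha\in\overline B).
\]
In particular $w(f)=v(f)$ for $f\in\mathcal F$. So $w\geq0$ on $\Sigma$, and $P_w=P_v$. For $f\in\mathcal F$ with roots $\alpha$ we have
\begin{equation}\label{taylor}
f(y-\tau T)=f(y)\prod_\alpha\Bigl(1-\frac{\tau T}{y-\alpha}\Bigr)=f(y)\Bigl(1+\sum_{i\geq1}b_{f,i}T^i\Bigr),
\end{equation}
where $b_{f,i}\in B(y)$ and $w(b_{f,i})>0$.

For every $c\in\overline B$ with $v(c)\geq0$, we have $w((y-\beta)/\tau-c)=0$. So the residue field of $w$ on $\overline B(y)$, and hence on $B(y)$, is transcendental over $\kappa$. The pair $(P_w,w)$ therefore has a model of dimension less than $n$. By our assumption and Lemma \ref{change}, it is uniformizable.

Write $\tau=\tau_1/\tau_2$ with $\tau_i\in P_0$. Choose a regular admissible model for $w$ containing $\Sigma$, the $b_{f,i}$, and some $\pi^M/\tau_2$. Spreading it out, we obtain a regular finitely generated $P$-algebra $A'\subset B(y)$ containing these elements, such that $w\geq0$ on $A'$ and $A'[1/\pi]$ is a localization of $P$.

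For $c\in\kappa$, let $\phi_c$ be the $B$-automorphism $y\mapsto y+\tau c$ of $B(y)$. For any given $h\in B(y)$, we have $v(\phi_c(h))=w(h)$ for all but finitely many $c$. Since $\kappa$ is infinite, we may choose $c$ such that $\phi_c(A')\subset V$ and $v(\phi_c(b_{f,i}))>0$ for all $f$ and $i$. Consider the regular local ring
\[
R':=\phi_c(A')_v.
\]
Setting $T=c$ in (\ref{taylor}) and applying $\phi_c$, we find that $f/\phi_c(f)$ is a unit of $R'$ for each $f\in\mathcal F$. Since $\phi_c(\Sigma)\subset R'$, it follows that $\Sigma\subset R'$. In particular $y\in R'$, so $R'$ is a model of $(P_v,v)$. It is admissible because $A'[1/\pi]$ is a localization of $P[1/\tau_2]$, and $\phi_c$ is an automorphism of the latter ring.

\medskip\noindent\emph{The cyclic case.}
Now $\calO:=V\cap B$ is a discrete valuation ring, and $\calO[y]_v$ is a regular local ring of dimension two. By \cite[Lem.\,12]{abh}, $V$ is the union of its iterated quadratic transforms along $v$. Let $Q$ be one of these that contains $\Sigma$. It is regular, and $Q[1/\pi]$ is a localization of $B[y]$. So we may write $Q=\calO[x_1,\dots,x_s]_v$, where $x_i=g_i/h$ with $g_i,h\in\calO[y]$, and where the $x_i$ include the elements of $\Sigma$ and some $\pi^M/h$. By regularity,
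\[
Q=\calO[X_1,\dots,X_s]_{\n}/(f_1,\dots,f_m),
\]
where the $f_j\in\calO[X]$ are linearly independent in $\n/\n^2$ after localizing at $\n$.

The pair $((P_0)_v,v)$ has dimension $n-1$. Choose a regular admissible model $S$ of it containing the coefficients of the $f_j$, the $g_i$, and $h$. Let $\n_0:=\n\cap S[X]$. The $f_j$ are a fortiori independent in the cotangent space of $S[X]_{\n_0}$, so $R':=S[X]_{\n_0}/(f_1,\dots,f_m)$ is a regular local domain. Since $\Frac(S)=B$, the localization of $R'$ at the kernel of $R'\to Q$ is $\Frac(Q)$, a field. Thus this kernel is zero, and $R'=S[x_1,\dots,x_s]_v$ is a regular model containing $\Sigma$. As $h$ is a unit in $R'[1/\pi]$, this ring is a localization of $S[1/\pi][y]$, hence of $P$.
\end{proof}

\begin{theorem}\label{pairs}
If $p>C(n)$, then every pair of dimension at most $n$ is uniformizable.
\end{theorem}

\begin{proof}
In dimension one, $\calV$ is a localization of the normalization of $R/H$, and is itself a regular admissible model. So let $n\geq2$, and assume the theorem in smaller dimensions.

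Applying Lemmas \ref{completion}, \ref{support}, \ref{algebraize}, and \ref{support} in this order, we reduce to the case in which $R$ is a domain essentially of finite type over a field and $H=0$. By Lemma \ref{change} and induction, we may assume that every model has dimension $n$. Choose a subfield $K\subset R$ over which $R$ is essentially of finite type and its residue field is finite. Then $K$ is infinite and $L:=\Frac(R)$ has transcendence degree $n$ over $K$. The residue field of $v$ is algebraic over $K$, since otherwise there would be a model of smaller dimension.

The value group $\Gamma$ is torsion-free of finite rank, so $\Gamma/m\Gamma$ is finite for every $m\geq1$. Choose a finitely generated subgroup $\Lambda_0$ such that
\begin{equation}\label{lattice}
\Gamma=\Lambda_0+C(n)!\,\Gamma.
\end{equation}
Let $A$ and $(t,y)$ be as in Theorem \ref{parameters}. The rings $R$ and $A$ have a common model. By Lemmas \ref{change}, \ref{completion}, and \ref{support}, it suffices to show that $(A_1,v)$ is uniformizable, where $A_1$ is the quotient of $\widehat A$ by the support of $v$. By induction we may assume that $\dim A_1=n$.

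Let $\kappa$ be a coefficient field of $\widehat A$. Then $S:=\kappa[[t,y]]\to A_1$ is finite and injective, of degree at most $C(n)<p$. Since $A$ is dense in $A_1$, the field $\Frac(A_1)$ has the same value group and residue field as $L$. The value group of $\Frac(S)$ has index at most $C(n)$ in $\Gamma$ and contains $\Lambda_0$, so it equals $\Gamma$ by (\ref{lattice}). Proposition \ref{polynomial} applies to the restriction of $v$ to $\kappa[t,y]$. Hence $(S,v)$ is uniformizable by Lemma \ref{completion}, and $(A_1,v)$ is uniformizable by Lemma \ref{unramified}.
\end{proof}

We can now prove the main theorem.

\begin{theorem}[Theorem \ref{main}]
Let $R$ be a quasi-excellent local domain of dimension at most $n$ and characteristic $p>C(n)$, with infinite residue field. For every valuation ring $V$ of $\Frac(R)$ dominating $R$, there is a finitely generated $R$-subalgebra of $V$ that is regular at the center of $V$.
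\end{theorem}

\begin{proof}
For valuations of rank one this is contained in Theorem \ref{pairs}. The class of local domains in the statement is closed under quotients by prime ideals, and under localizing a finitely generated birational extension at a prime. By the theorem of Novacoski and Spivakovsky \cite[Th.\,1.1]{ns}, local uniformization of all rank one valuations in such a class implies local uniformization of all valuations in it.
\end{proof}

\section{Finiteness of motivic direct images}\label{motsec}

In this section we deduce Theorem \ref{motivic}. Throughout, $K$ is an infinite field of characteristic $p>C(n)$, and all schemes are separated and of finite type over $K$. The following lemma takes the place of a global resolution of singularities.

Call a contravariant functor from $S$-schemes to a stable $\infty$-category \emph{excisive} if it kills the empty scheme and sends Zariski Mayer--Vietoris squares and abstract blowup squares to cartesian squares. We use the same word for covariant functors with the dual property.

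\begin{lemma}\label{devissage}
An excisive functor that vanishes on all regular $S$-schemes of dimension at most $n$ vanishes on all $S$-schemes of dimension at most $n$.
\end{lemma}

\begin{proof}
Taking mapping spectra, we reduce to a contravariant functor $h$ with values in spectra. We show that $h(X)=0$ by induction on $m:=\dim X\leq n$. Using abstract blowup squares, we may assume that $X$ is integral. By induction, $h(X)\to h(X')$ is then an isomorphism for every proper birational $X'\to X$ with $X'$ integral.

For each such $X'$ there is a Zariski descent spectral sequence \cite{bg}
\[
E_2^{a,b}=\mathrm{H}^a(X',\mathcal H^b_{X'})\Longrightarrow h^{a+b}(X'),
\]
concentrated in the range $0\leq a\leq m$, where $\mathcal H^b_{X'}$ is the sheafification of $h^b$. Pass to the filtered colimit over $X'$. The abutment remains $h^*(X)$. The $E_2$ terms become cohomology groups of sheaves on the Riemann--Zariski space $\varprojlim X'$. Their stalks at a valuation $v$ are the groups $\varinjlim h^b(U)$, where $U$ runs through the open neighborhoods of the centers of $v$ on the various $X'$. By Theorem \ref{main}, the regular $U$ are cofinal. Thus the stalks vanish, and so does $h(X)$.
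\end{proof}

We use the six operations on $\SH$ from \cite{ayoub,cd}, in their $\infty$-categorical form, together with two consequences of known results.

First, fix $N\in\SH(S)$. As functors of $f\colon X\to S$, both $f_*f^*N$ and $f_!f^!N$ are excisive. For the former this is cdh descent \cite[\S3.3]{cd}. It implies the claim for the latter, because $q_!q^!=\iHom(q_*\one,-)$ for proper $q$, while $j_!j^!=j_!\one\otimes-$ for an open immersion $j$.

Second, if $Y$ is regular, then $\omega_Y$ is Zariski locally a shifted Tate twist of $\one_Y$. To see this, embed $Y$ locally in an affine space and apply absolute purity in equal characteristic \cite[App.\,C]{dfjk}, which identifies $i^!\one$ with the Thom spectrum of the negative of the normal bundle for a closed immersion $i$ of regular schemes over a field.

\begin{proof}[Proof of Theorem \ref{motivic}]
(i) Let $f\colon X\to S$ have $\dim X\leq n$. If $X$ is regular, then $f_!\omega_X\in\calC_n(S)$ by purity and Mayer--Vietoris. Applying Lemma \ref{devissage} to the functor $X\mapsto f_!\omega_X$ with values in the Verdier quotient $\SH(S)/\calC_n(S)$, we find that
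\begin{equation}\label{constructible}
f_!\omega_X\in\calC_n(S)\quad\text{whenever }\dim X\leq n.
\end{equation}
Next consider the natural map of excisive functors
\begin{equation}\label{bidual}
f_*\one_X\longrightarrow f_*D_X\omega_X=D_S(f_!\omega_X).
\end{equation}
It is an isomorphism when $X$ is regular, since $\omega_X$ is then invertible. By Lemma \ref{devissage} applied to its cofiber, it is an isomorphism whenever $\dim X\leq n$.

By Nagata compactification and localization, $\calC_n(S)$ is generated by the Tate twists of $f_*\one_X$ with $f$ proper and $\dim X\leq n$. For such $f$ we have $D_S(f_*\one_X)=f_!\omega_X$. This object lies in $\calC_n(S)$ by (\ref{constructible}), and the biduality map of $f_*\one_X$ is (\ref{bidual}).

(ii) By definition, $g_!$ carries $\calC_n(S)$ into $\calC_n(T)$. For $M\in\calC_n(S)$, part (i) therefore gives
\[
g_*M\simeq g_*D_SD_SM\simeq D_T\,g_!\,D_SM\in\calC_n(T).
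\]

(iii) Let $K$ be perfect and $N\in\SH(K)$. For $f\colon X\to\Spec(K)$, the natural map $f_!\omega_X\otimes N\to f_!f^!N$ is an isomorphism when $X$ is smooth. Regular $K$-schemes are smooth, so by Lemma \ref{devissage} it is an isomorphism whenever $\dim X\leq n$. When $f$ is proper, it is the map
\[
\iHom(f_*\one_X,\one)\otimes N\longrightarrow\iHom(f_*\one_X,N).
\]
As $N$ is arbitrary, $f_*\one_X$ is dualizable. Dualizable objects form a thick subcategory stable under Tate twists, so all objects of $\calC_n(\Spec K)$ are dualizable. By (\ref{constructible}), these include $\Sigma^\infty X_+=f_!\omega_X$ for every smooth $X$ of dimension at most $n$.
\end{proof}

\end{document}
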